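\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\cSq}{\overline{\mathrm{Sq}}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{Smoothing finite $H$-spaces without associativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simply connected finite $H$-space is homotopy equivalent to a closed parallelizable manifold if its dimension is at least eight times the largest degree of a rational generator. Among those without $2$-torsion, this holds with finitely many exceptions. Nothing is assumed about the multiplication.
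\end{abstract}
\maketitle

\section{Introduction and statement of the results}

Let $X$ be a connected finite CW complex with a product
\[
\mu:X\times X\to X .
\]
If $X$ is a closed oriented manifold and the maps $\mu(x,\cdot)$ and $\mu(\cdot,y)$ have non-zero degree, then $X$ is a $\Gamma$-manifold in the sense of Hopf \cite{Ho}, and its rational cohomology is an exterior algebra on classes of odd degree. Albers, Frauenfelder and Solomon \cite{AFS} found such a product on the Lagrangian Grassmannians of odd rank. Hanke and Quast \cite{HQ} then showed that, for nilpotent manifolds, Hopf's condition on the cohomology is also sufficient. Products with a unit are much more rigid, and for them the classical question goes in the other direction: does the product force $X$ to be a manifold? We study this question with no further hypothesis on $\mu$.

\begin{Def}
The pair $(X,\mu)$ is a \emph{finite $H$-space} if $\mu$ has a two-sided unit up to homotopy. By the theorems of Hopf and Borel, the rational and the mod $2$ Poincar\'e polynomials of $X$ then have the form
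\[
\prod_{i=1}^r(1+t^{d_i}),\quad d_1\le\dots\le d_r,\qquad\text{and}\qquad\prod_i(1+t^{p_i}).
\]
We call $n=d_1+\dots+d_r$ the \emph{dimension} of $X$, and we put $p=\max_i p_i$.
\end{Def}

Browder proved that $X$ satisfies Poincar\'e duality in dimension $n$ \cite{B1}. If $X$ is simply connected and $n\not\equiv2\pmod4$, then $X$ is homotopy equivalent to a closed parallelizable manifold, see \cite{B2,BS,Kam}. For $n\equiv2\pmod 4$ a Kervaire invariant stands in the way. Bauer, Kitchloo, Notbohm and Pedersen \cite{BKNP}, building on \cite{KN}, proved that finite \emph{loop} spaces are parallelizable manifolds, and they record the question for $H$-spaces as open. Their proof needs a classifying space. Our main result depends only on the Betti numbers of $X$.

\begin{Thm}\label{thm:main}
Let $X$ be a simply connected finite $H$-space with $n\ge 8p$. Then $X$ is homotopy equivalent to a closed smooth parallelizable manifold. In particular, this is the case if
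\[
d_1+\dots+d_r\ge 8d_r .
\]
\end{Thm}

The second result shows that, in the absence of $2$-torsion, this inequality can fail only in bounded dimension.

\begin{Thm}\label{thm:bound}
There is a constant $C$ such that every non-contractible simply connected finite $H$-space without $2$-torsion in its integral homology satisfies
\[
d_r\le C\,n^{7/8}\log n .
\]
\end{Thm}

By a theorem of Curjel and Douglas \cite{CD} there are only finitely many homotopy types of finite $H$-spaces in each dimension. We obtain the following Corollary.

\begin{Cor}
With at most finitely many exceptions up to homotopy equivalence, every simply connected finite $H$-space without $2$-torsion is homotopy equivalent to a closed smooth parallelizable manifold.
\end{Cor}

\begin{Rmk}
Theorem \ref{thm:main} allows arbitrary torsion, and the Pontryagin product need not be associative even in homology. It applies to every simply connected finite $H$-space with the rational Betti numbers of $SU(l)$ or $Sp(l)$ for $l\ge16$, or with the mod $2$ Betti numbers of $E_8$, where $n=248$ and $p=30$.
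\end{Rmk}

A Lie group bounds because it is a circle bundle, and \cite{BKNP} constructs a similar fibration for loop spaces. An $H$-space has no subgroups to divide by. We show that its cohomology nevertheless contains a subalgebra of index two which behaves like the cohomology of a quotient by a sphere. The self-duality of Browder and Spanier \cite{BS} turns the Kervaire form on this subalgebra into a functional Steenrod operation, to which the associator of $\mu$ contributes. Only operations of degree less than $4p$ are directly visible there, and the Adem relations propagate this bound. Theorem \ref{thm:bound} rests on the method of Adams and Atiyah \cite{AA}, which Hubbuck \cite{Hu} applied to $H$-spaces. The new point is that no generator is required to be primitive.

These results do not answer the general question completely. Simply connected $H$-spaces with $n\equiv2\pmod4$ and $n<8p$ are not covered, and we do not treat non-trivial fundamental groups, for which see \cite{CW}.

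\section{Proof of Theorem \ref{thm:main}}

In this section (co)homology has coefficients in $\F$. Classes may be inhomogeneous, and a class has \emph{degree $\le a$} if its components above degree $a$ vanish. We write $\Sq=\sum_i\Sq^i$ for the total square and $\cSq=\sum_i\chi(\Sq^i)$ for its inverse. Pointed spaces are identified with their suspension spectra, and $Y^\vee$ is the Spanier--Whitehead dual of $Y$. We use the splitting $Y_+=Y\vee S^0$ in which $Y$ is the fibre of the collapse $\ep:Y_+\to S^0$. We may assume that the unit of $X$ is strict and that $X$ is not contractible. Put $H=H^*(X_+)$ and $\Delta=\mu^*$.

Hopf algebras will be connected and finite-dimensional, with commutative and associative product. The coproduct need not be coassociative. By Borel's theorem \cite[\S7]{MM} such an algebra has the form
\begin{equation}\label{eq:borel}
\bigotimes_i\F[z_i]/(z_i^{h_i}),
\end{equation}
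where the $h_i$ are powers of $2$. The exponents $p_i$ in its Poincar\'e polynomial are determined by that polynomial, and they are the degrees of the non-zero elements $z_i^{2^a}$. For $H$ we thus have $h_i|z_i|\le2p$.

The last sentence of the theorem follows from the inequality $p\le d_r$, which is Lemma \ref{lm:rational} below. By \cite{Kam} we may assume that $n=2m$ with $m$ odd. Let $\gamma:X_+\to S^n$ be the collapse onto the top cell. By \cite{BS},
\[
\gamma\circ\mu:X_+\wedge X_+\to S^n
\]
is a duality map. Hence there is a stable map $f:S^n\to X_+$ with
\begin{equation}\label{eq:f}
\gamma\circ\mu\circ(1\wedge f)\simeq\ep\wedge1:X_+\wedge S^n\to S^n .
\end{equation}
Restricting to the unit shows that $f$ has degree one. So $f$ is represented by a framed manifold $M$ with a map $M\to X$ of degree one.

For $u\in H^m$ let $C_u$ be the cofibre of $u\circ f:S^n\to K(\F,m)$. Let $\iota\in H^m(C_u)$ be the fundamental class and $e\in H^{n+1}(C_u)$ the class of the new cell. Then
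\begin{equation}\label{eq:q}
\Sq^{m+1}\iota=q(u)\,e,\qquad \Sq^k\iota=0\quad\text{for }k>m+1,
\end{equation}
for some $q(u)\in\F$. The function $q$ is a quadratic refinement of the intersection form on $H^m$. The surgery obstruction of $M\to X$ is the sum of the Arf invariant of $q$ and the Kervaire invariant of $M$, see \cite{B4,B5,Br}.

Suppose that the Arf invariant of $q$ vanishes. Take the connected sum of $M$ with a second copy of $M$ which is mapped to a point. The resulting normal map has zero obstruction, so $X$ is homotopy equivalent to a closed stably parallelizable manifold. This manifold has even dimension and Euler characteristic zero, and is therefore parallelizable \cite{BK}. Theorem \ref{thm:main} is thus reduced to the following proposition.

\begin{Prop}\label{prop:arf}
If $m\ge4p$, then $q$ vanishes on a subspace of $H^m$ of half the dimension. In particular, its Arf invariant is zero.
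\end{Prop}

\begin{proof}
\emph{Step 1: the subspace.} Let $j>0$ be the largest degree in which $H$ is not spanned by products of classes of positive degree and by the images of the $\Sq^i$, $i>0$. Choose a non-zero functional $\sigma$ on $H^j$ which vanishes on all these classes, and extend it by zero to $H$. Then
\[
\partial=(\sigma\otimes1)\Delta:H\to H
\]
is a derivation of degree $-j$ which commutes with $\Sq$.

The classes of degree $\le j$ generate $H$ under products and Steenrod squares. Hence two derivations which commute with $\Sq$ are equal as soon as they agree in degrees $\le j$. In these degrees $\partial h=\sigma(h)\cdot1$. Applying this to derivations $H\to H$, and to derivations $H\to H\otimes H$ along $\Delta$, we find
\begin{equation}\label{eq:der}
\partial=(1\otimes\sigma)\Delta,\qquad\partial^2=0,\qquad\Delta\partial=(\partial\otimes1)\Delta=(1\otimes\partial)\Delta .
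\end{equation}
So $N=\ker\partial$ is a sub-Hopf algebra which is closed under $\Sq$. Choose $v\in H^j$ with $\partial v=1$. From $h=\partial(vh)+v\,\partial h$ we get
\[
H=N\oplus vN,
\]
and multiplication by $v$ is injective on $N$. In particular $N^n=0$, so $N^m$ is isotropic. Moreover $N^{m-j}$ pairs trivially with $N^{m+j}$. Since $H^{m+j}=N^{m+j}\oplus vN^m$, Poincar\'e duality gives $\dim N^{m-j}\le\dim N^m$. As $H^m=N^m\oplus vN^{m-j}$, the isotropic subspace $N^m$ has half the dimension of $H^m$. We show that $q$ vanishes on it.

We need two auxiliary choices. By Lemma \ref{lm:small} below there is a class $b\in H$ such that
\begin{equation}\label{eq:b}
b\text{ has degree}\le p,\qquad \Sq\, b\text{ has degree}\le j,\qquad\partial b=\partial\,\Sq\,b=1 .
\end{equation}
By Lemma \ref{lm:A} there are a finite connected pointed complex $A$, a pointed map $g:A\to X$ and a class $s\in H_j(A)$ such that $g^*$ kills $N$ in positive degrees and $\langle g^*v,s\rangle=1$. Then $g^*h=\sigma(h)g^*v$ for $h$ of positive degree, and therefore
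\begin{equation}\label{eq:g}
(g^*\otimes1)\Delta h=1\otimes h+g^*v\otimes\partial h,\qquad
(1\otimes g^*)\Delta h=h\otimes1+\partial h\otimes g^*v .
\end{equation}
Consider the maps $a_1,a_2:X\times A\times X\to X$ given by
\[
a_1(x,a,x')=x\big(g(a)x'\big),\qquad a_2(x,a,x')=\big(x\,g(a)\big)x' .
\]
They need not be homotopic. However, by \eqref{eq:der} and \eqref{eq:g} both send $h$ to $\Delta h+g^*v\cdot\Delta\partial h$, where $\Delta h$ and $\Delta\partial h$ live on the two outer factors. So
\begin{equation}\label{eq:assoc}
a_1^*=a_2^* .
\end{equation}

\emph{Step 2: a formula for $q$.} Let $\ell:A\wedge X_+\to X_+$ be the restriction of $\mu\circ(g\times1)$ to the summand $A\wedge X_+$ of $(A\times X)_+$. Let $C$ be the cofibre of
\[
(f,\ell):S^n\vee(A\wedge X_+)\to X_+ .
\]
Fix $u\in N^m$. By \eqref{eq:g}, the projection $A\times X\to X$ and $\mu\circ(g\times1)$ pull $u$ back to the same class. So $u:X\to K(\F,m)$ extends to the homotopy coequalizer of these two maps, which is a space. Since $\ell$ is a restriction of their difference, we obtain a map $C\to C_u$. Let $\bar u$ and $\bar e$ be the pull-backs of $\iota$ and $e$ to $C$. They satisfy the relations \eqref{eq:q}.

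Now we dualize. Put $B=A\wedge X_+$ and $Z=S^n\wedge B^\vee$. The duality $\gamma\circ\mu$ identifies $S^n\wedge(X_+)^\vee$ with $X_+$, and hence $Z$ with $X_+\wedge A^\vee$. By \eqref{eq:f}, the spectrum $C'=S^{n+1}\wedge C^\vee$ is the cofibre of
\[
(\ep,\rho_+):X_+\to S^0\vee Z,
\]
where $\rho_+$ is adjoint to $\gamma\circ a_1:X_+\wedge B\to S^n$. Equivalently, $C'$ is the cofibre of the restriction $\rho:X\to Z$ of $\rho_+$. We have $H^*(Z)=H\otimes H^*(A^\vee)$, where $H^{-i}(A^\vee)=\tilde H_i(A)$ is concentrated in degrees $\le-1$. In cohomology we may replace $a_1$ by $a_2$, so \eqref{eq:g} gives
\[
\rho_+^*(h\otimes\alpha)=\langle g^*v,\alpha\rangle\,\partial h .
\]
The class $y_0=\Sq\,b\otimes s$ has degree $\le0$, and $\rho_+^*y_0=1$. Hence $(1,y_0)\in H^*(S^0\vee Z)$ lifts to a class $y\in H^*(C')$ of degree $\le0$.

Under the duality pairing $H^i(C')\otimes H^{n+1-i}(C)\to\F$, the value $\langle y,\bar e\rangle$ is the restriction of $y$ to $S^0$, which is $1$. The class $y$ only sees the components of $\Sq\,\bar u$ in degrees $\ge n+1$. By \eqref{eq:q} we conclude that
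\begin{equation}\label{eq:formula}
q(u)=\langle y,\Sq\,\bar u\rangle=\langle\cSq\,y,\bar u\rangle .
\end{equation}
It remains to show that the component of $\cSq\,y$ in degree $m+1$ is zero.

\emph{Step 3: a bound on Steenrod squares.} The restriction of $\cSq\,y$ to $Z$ is $b\otimes\cSq\,s$. It is a sum of classes
\[
z=b'\otimes\alpha,
\]
where $b'$ is a homogeneous component of $b$ and $\alpha\in H^*(A^\vee)$ is homogeneous. Note that $|b'|\le p$ and that $\partial b'$ is a constant. We claim that each such $z$ has a homogeneous lift $\tilde z\in H^*(C')$ for which $\Sq\,\tilde z$ has degree $\le4p-1$.

Write $\rho=\rho_1+\rho_2$, where $\rho_1$ is adjoint to $\gamma\circ a_2$ and $\rho_2$ is adjoint to
\[
\theta=\gamma\circ(a_1-a_2):X\wedge B\to S^n .
\]
Let $C_1$ and $C_2$ be the cofibres of $\rho_1$ and $\rho_2$. It suffices to find lifts with the stated property in $C_1$ and in $C_2$. Indeed, two such lifts glue to a class on $C_1\cup_ZC_2$. By \eqref{eq:assoc} we have $\rho_2^*=0$, so the Mayer--Vietoris sequence shows that $H^*(C_1\cup_ZC_2)$ injects into $H^*(C_1)\oplus H^*(C_2)$. Hence the glued class obeys the same bound, and we pull it back along the map $C'\to C_1\cup_ZC_2$ induced by the pinch map $X\to X\vee X$.

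The map $\rho_1$ is adjoint to the restriction $\lambda:X\wedge A\to X_+$ of $\mu\circ(1\times g)$. That is, $\rho_1$ is the composite
\[
X\longrightarrow X\wedge A\wedge A^\vee\xrightarrow{\ \lambda\wedge1\ }X_+\wedge A^\vee=Z .
\]
So the identity of $Z$ extends to a map $C_1\to C_\lambda\wedge A^\vee$, where $C_\lambda$ is the cofibre of $\lambda$. Since $\partial b'$ is constant, \eqref{eq:g} gives $\lambda^*b'=0$, and $b'$ lifts to a class $\tilde b'\in H^*(C_\lambda)$. The map $\lambda$ factors through the summand $X$, and its suspension is a map of spaces, namely the Hopf construction. Thus $\Sigma C_\lambda$ is a suspension spectrum, and $\Sq\,\tilde b'$ has degree $\le2p+1$. The pull-back of $\tilde b'\otimes\alpha$ to $C_1$ is therefore a lift of $z$ whose total square has degree $\le2p$.

In the same way, the identity of $Z=S^n\wedge B^\vee$ extends to a map $C_2\to C_\theta\wedge B^\vee$, where $C_\theta$ is the cofibre of $\theta$. By Lemma \ref{lm:top}, the generator $\omega$ of $H^n(S^n)$ has a lift $\tilde\omega\in H^n(C_\theta)$ such that $\Sq\,\tilde\omega$ has degree $\le n+2p$. Write $z=\omega\otimes z'$. Since $\Sq\,z=\Sq\,b'\otimes\Sq\,\alpha$ has degree $\le2p-1$, the class $\Sq\,z'$ has degree $\le2p-1-n$. So the pull-back of $\tilde\omega\otimes z'$ to $C_2$ is a lift of $z$ whose total square has degree $\le4p-1$. This proves the claim.

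Finally, let $M_0$ be the kernel of $H^*(C')\to H^*(Z)$. It is a quotient of $H^{*-1}(X)$, so $\Sq^lx=0$ whenever $x\in M_0$ is homogeneous and $l\ge|x|$. By the claim, each homogeneous component of $\cSq\,y$ is congruent modulo $M_0$ to a homogeneous class whose total square has degree $\le4p-1\le m$. Lemma \ref{lm:adem} now shows that the component of $\cSq\,y$ in degree $m+1$ vanishes, and $q(u)=0$ by \eqref{eq:formula}.
\end{proof}

We turn to the lemmas used above.

\begin{Lemma}\label{lm:small}
There is a class $b$ satisfying \eqref{eq:b}.
\end{Lemma}

\begin{proof}
Let $F_{a,c}$ be the space of all $h\in H$ such that $h$ has degree $\le a$ and $\Sq\,h$ has degree $\le c$. Put
\[
G=\bigoplus_{a,c}F_{a,c}/(F_{a-1,c}+F_{a,c-1}).
\]
This is the associated bigraded space of two filtrations of $H$. Both are compatible with product and coproduct, because $\Sq$ is an automorphism of the Hopf algebra $H$. Two filtrations of a vector space have a common adapted basis, so forming $G$ commutes with tensor products. Hence $G$ is a Hopf algebra. Graded by $a$, it is connected and has the same Poincar\'e polynomial as $H$. By Borel's theorem it is generated by elements with $a\le p$.

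Choose $a$ minimal such that $F_{a,j}$ contains a class $b$ with $\sigma(b)=1$. Such classes exist, for instance $\cSq\,v$, because $\sigma\circ\Sq=\sigma$. Suppose that $a>p$. Then $b$ is congruent modulo $F_{a-1,j}+F_{a,j-1}$ to a sum of products of classes without constant term. The functional $\sigma$ kills these products, and it kills $F_{a,j-1}$ since $\sigma=\sigma\circ\Sq$. So $\sigma$ is non-zero on $F_{a-1,j}$, a contradiction. Thus $b\in F_{p,j}$. Finally $\partial\,\Sq\,b=\sigma(\Sq\,b)=1$, and applying $\cSq$ gives $\partial b=1$.
\end{proof}

\begin{Lemma}\label{lm:A}
There are a finite connected pointed complex $A$ and a pointed map $g:A\to X$ such that $g^*$ kills $N$ in positive degrees and $g^*v\ne0$.
\end{Lemma}

\begin{proof}
Write $N$ in the form \eqref{eq:borel}. Its generators define a map
\[
X\to K=\prod_iK(\F,|z_i|).
\]
The space $K$ is simply connected, so the homotopy fibre $F$ is connected. The classes of positive degree in $N$ vanish on $F$. We show that $v$ does not, by a standard collapse argument, compare \cite{Sm}.

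The algebra $R=H^*(K)$ is polynomial on the fundamental classes $\iota_i$ and certain of their iterated squares. Its image in $H$ is $N$. The kernel of $R\to N$ is generated by a regular sequence, consisting of the $\iota_i^{h_i}$ and of one relation for each further generator, which expresses it as a polynomial in the $\iota_i$. So $\Tor^R(N,\F)$ is an exterior algebra on $\Tor_1$. Since $H=N\oplus vN$, the algebra $\Tor^R(H,\F)$ is generated by $\Tor_0$ and $\Tor_1$, and $v$ is non-zero in $\Tor_0$. The differentials $d_k$, $k\ge2$, of the Eilenberg--Moore spectral sequence vanish on these generators. Hence it collapses and $v|_F\ne0$. Let $A$ be a finite connected subcomplex of a CW model of $F$ on which $v$ is non-zero.
\end{proof}

\begin{Lemma}\label{lm:top}
The generator of $H^n(S^n)$ has a lift $\tilde\omega\in H^n(C_\theta)$ such that $\Sq\,\tilde\omega$ has degree $\le n+2p$.
\end{Lemma}

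\begin{proof}
Let $T$ be the homotopy coequalizer of $a_1$ and $a_2$. By \eqref{eq:assoc}, the restriction $H^*(T_+)\to H$ is onto. Its kernel $J$ has square zero, because $T/X$ is a suspension. Write $H$ in the form \eqref{eq:borel} and choose homogeneous lifts $\tilde z_i$ of the generators. Let $V$ be the span of the monomials $\prod_i\tilde z_i^{e_i}$ with $e_i<h_i$, so that $H^*(T_+)=V\oplus J$. Let $J_0$ be the ideal generated by the elements of $J$ of degree $\le2p$. Since $J^2=0$, every element of $V+J_0$ has degree $\le n+2p$.

We have $h_i|z_i|\le2p$, so $\tilde z_i^{h_i}\in J_0$. Hence $V+J_0$ is a subring. It contains all classes of degree $\le2p$, in particular all $\Sq\,\tilde z_i$. Therefore it contains the total square of $\prod_i\tilde z_i^{h_i-1}$, which is a lift of the top class of $X$.

Let $T_0$ be the cofibre of $a_1-a_2:X\wedge B\to X_+$. There are natural maps $T_0\to T_+$ and $T_0\to C_\theta$. The second is injective in cohomology, and its image contains every lift of the top class of $X$. We take for $\tilde\omega$ the class which corresponds to the pull-back of $\prod_i\tilde z_i^{h_i-1}$.
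\end{proof}

\begin{Lemma}\label{lm:adem}
Let $M_0\subset M$ be modules over the Steenrod algebra such that $\Sq^lx=0$ whenever $x\in M_0$ is homogeneous and $l\ge|x|$. Let $y\in M$ have degree $\le0$, and let $Y_i$ be the component of $\cSq\,y$ in degree $i$. Let $t>0$. Suppose that each $Y_i$ is congruent modulo $M_0$ to a class of degree $i$ whose total square vanishes in degree $t$. Then $Y_t=0$.
\end{Lemma}

\begin{proof}
Put $S(x)=\sum_ix^i\Sq^i$. In the form given by Bullett and Macdonald \cite{BM}, the Adem relations say that $S(x+x^2)S(1)=S(1+x)S(x^2)$. Equivalently,
\[
S(x^2)S(1)^{-1}=S(1+x)^{-1}S(x+x^2).
\]
In degree $k$ of the Steenrod algebra this reads
\[
\sum_lx^{2l}\,\Sq^l\chi(\Sq^{k-l})=(1+x)^k\sum_ax^a\,\chi(\Sq^{k-a})\Sq^a .
\]
So the polynomial $\sum_lw^l\,\Sq^l\chi(\Sq^{k-l})$ in $w=x^2$ is divisible by $(1+w)^{\lceil k/2\rceil}$. Apply this with $k=t+i$ to the component of $y$ in degree $-i$, and sum over $i\ge0$. It follows that
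\[
F(w)=\sum_lw^l\,\Sq^lY_{t-l}
\]
is divisible by $(1+w)^{\lceil t/2\rceil}$. If $2l\ge t$, then $\Sq^l$ kills $M_0$ in degree $t-l$, and so $\Sq^lY_{t-l}=0$ by hypothesis. Thus $F$ has degree less than $t/2$. Hence $F=0$ and $Y_t=F(0)=0$.
\end{proof}

The last lemma belongs to Browder's theory of differential Hopf algebras \cite{B3}. We include a proof.

\begin{Lemma}\label{lm:rational}
We have $p\le d_r$.
\end{Lemma}

\begin{proof}
For a Hopf algebra $E$ let $p(E)$ be the largest exponent in its Poincar\'e polynomial. The pages of the Bockstein spectral sequence of $X$ are differential Hopf algebras with top degree $n$. The first has $p(E)=p$ and the last has $p(E)=d_r$. So it suffices to prove $p(E)\le p(H(E))$ for every differential Hopf algebra $E$ whose top class survives.

If $E$ is primitively generated, then $p(E)$ is the largest degree of a primitive element. For general $E$, filtering by powers of the augmentation ideal gives a primitively generated Hopf algebra with the same Poincar\'e polynomial. Hence primitive elements always have degree $\le p(E)$, and the dual algebra $E^*$ is generated in degrees $\le p(E)$.

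Suppose first that $E$ is primitively generated, and put $p'=p(H(E))$. The top class of $E^*$ is a sum of products of cycles of degree $\le p'$. The subalgebra of $E^*$ generated in degrees $\le p'$ is a subcoalgebra, so its annihilator is an ideal of $E$. This ideal does not contain the top class, and is therefore zero. Thus $E$ has no primitive elements above degree $p'$, and $p(E)\le p'$.

In general, consider the spectral sequence of the augmentation filtration. Its first page with a non-zero differential, if there is one, is primitively generated. The later pages have smaller dimension than $E$, and we conclude by induction on $\dim E$.
\end{proof}

\section{Proof of Theorem \ref{thm:bound}}

In this section cohomology and complex $K$-theory are localized at $2$. The ring $H^*(X)$ is exterior on classes $x_i$ of degree $d_i$. Put $d_r=2k-1$ and
\[
T=\{1+d_a\}\cup\{2+d_a+d_b\}\cup\{1+d_a+d_b+d_c\},
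\]
where $a,b,c$ range over $1,\dots,r$. The theorem follows from the next proposition together with the count $|T|=O(n^{7/8})$ in Lemma \ref{lm:count}, since $k\le n$.

\begin{Prop}\label{prop:K}
We have $k<1+|T|\,(2+\log_2k)$.
\end{Prop}

\begin{proof}
We first recall some standard facts, see \cite{Kane}. The Eilenberg--Moore spectral sequence for $\Omega X$ collapses, and the Pontryagin ring $H_*(\Omega X)$ is commutative because $X$ is an $H$-space. It follows that $H_*(\Omega X)$ is polynomial on generators of degree $d_i-1$. Let $X_1\subset X_2\subset\cdots$ be the bar filtration of $X\simeq B\Omega X$. We use the simplicial model of \cite{Se}, which is functorial and preserves products, so that $\mu(X_a\times X_b)\subset X_{a+b}$. Then
\[
X_1=S:=\Sigma\Omega X,\qquad X_a/X_{a-1}\simeq S^{\wedge a}.
\]
The $E_1$-term of the multiplicative spectral sequence of this filtration is the cobar complex $C^a=\tilde H^*(S)^{\otimes a}$, with differential $d$. Its cohomology is the exterior algebra on $V=\ker(d:C^1\to C^2)$, and the spectral sequence collapses at $E_2$. Here $V$ is a direct summand of $C^1$, with basis the restrictions $\bar x_i$ of the $x_i$. The group $C^a$ is concentrated in degrees congruent to $a$ modulo $2$. Consequently $H^*(X_3)$ is torsion-free, its even part is spanned by $1$ and the $x_ax_b$, and products of more than three of the $x_i$ vanish on $X_3$.

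Let $P$ be the mapping cone of the Hopf construction
\[
\Sigma(S\wedge S)\to\Sigma X_3
\]
of $\mu:S\times S\to X_3$, and let $\delta:C^2\to H^{*+2}(P)$ be the coboundary. In cohomology the Hopf construction kills the odd part of $H^*(X_3)$, and it sends $x_ax_b$ to $\pm(\bar x_a\otimes\bar x_b-\bar x_b\otimes\bar x_a)$. Hence $H^*(P)$ is torsion-free and $\delta(\bar x_r\otimes\bar x_r)$ is not divisible by $2$.

The Hopf construction extends over $\Sigma W$, where $W=(X_2\wedge S)\cup(S\wedge X_2)$. So $P$ is the homotopy pushout of
\begin{equation}\label{eq:push}
\Sigma X_3\longleftarrow\Sigma W\longrightarrow\Sigma W',\qquad W'=W/(S\wedge S)\simeq S^{\wedge3}\vee S^{\wedge3}.
\end{equation}
The restriction of $\delta w$ to $\Sigma W'$ is $((d\otimes1)w,(1\otimes d)w)$ up to signs. We deduce the following, with $2$-local or rational coefficients.
\begin{itemize}
\item[$(*)$] A class in $\tilde H^*(P)$ which vanishes on $\Sigma X_3$ and on $\Sigma W'$ lies in $\delta(V\otimes V)$.
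\end{itemize}

We now pass to $K$-theory. The spaces $X$, $S$, $X_3$, $W'$ and $P$ have torsion-free cohomology of finite type. For each of them the Chern character is injective, and the associated graded of the skeletal filtration is the cohomology. We call the lowest non-zero component of the Chern character the \emph{leading term}. Choose $v_i\in K^1(X)$ with leading term $x_i$, and let $V_K\subset K^1(S)$ be the span of their restrictions $\bar v_i$. Then $\ch V_K\subset V\otimes\Q$.

The square-free monomials in the $v_i\otimes1$ and $1\otimes v_i$ form a basis of $K^*(X\times X)$ which is adapted to the skeletal filtration. So the reduced coproduct of $v_r$ is a linear combination of such monomials of filtration $\ge d_r$. Each of them involves both factors and has odd length, hence length at least $3$. On $W$ the monomials of length greater than $3$ vanish. Those of length $3$ are, up to sign, the images of the corresponding tensors $\bar v_a\otimes\bar v_b\otimes\bar v_c$ in one of the two summands of $K^1(W')$. Thus on $W$ the reduced coproduct of $v_r$ is the image of a class
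\[
\varphi\in V_K^{\otimes3}\oplus V_K^{\otimes3}\subset K^1(W')
\]
of filtration $\ge d_r$. By \eqref{eq:push} there is a class $y\in\tilde K^0(P)$ which restricts to the suspension of $v_r$ on $\Sigma X_3$ and to the suspension of $\varphi$ on $\Sigma W'$.

If the leading term of $y$ has degree less than $2k$, it lies in $\delta(V\otimes V)$ by $(*)$. We remove it by subtracting an element of $\delta(V_K\otimes V_K)$, which changes neither restriction. Repeating this, we may assume that the leading term of $y$ has degree $2k$. It then restricts to the suspension of $x_r$. By the formula for cup products in the mapping cone of a Hopf construction, see \cite{BT,Th}, its square is $\pm\delta(\bar x_r\otimes\bar x_r)$. Let $L$ be the quotient of $\tilde K^0(P)$ by the classes of filtration greater than $4k$. This is a finitely generated free module, and we have shown that
\begin{equation}\label{eq:square}
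y^2\notin2L .
\end{equation}

On the other hand, if $2s\notin T$, then the component of $\ch y$ in degree $2s$ vanishes on $\Sigma X_3$ and on $\Sigma W'$, and by $(*)$ it is zero. So in $L\otimes\Q$ we have
\[
y=\sum_sy_s,\qquad k\le s\le2k,\quad 2s\in T,
\]
where the Adams operations act by $\psi^2y_s=2^sy_s$ and $\psi^3y_s=3^sy_s$. Lagrange interpolation gives
\[
y_s=\prod_{t\ne s}\frac{\psi^3-3^t}{3^s-3^t}\;y,
\]
with $t$ running over the same index set. The $2$-adic valuation of $3^s-3^t$ is at most $2+\log_2k$. If $k\ge1+|T|(2+\log_2k)$, then $2^sy_s\in2L$ for all $s$, and hence $\psi^2y\in2L$. Since $\psi^2y\equiv y^2\pmod 2$, this contradicts \eqref{eq:square}.
\end{proof}

\begin{Lemma}\label{lm:count}
We have $|T|=O(n^{7/8})$, with an absolute implied constant.
\end{Lemma}

\begin{proof}
Let $s_i$ be the number of distinct sums of $i$ of the numbers $d_a$, repetitions allowed. Then $s_0=1$ and $|T|\le s_1+s_2+s_3$. Let $x>0$. The sums all of whose terms are $\le x$ take at most $ix$ values. Since the $d_a$ add up to $n$, at most $n/x$ of them exceed $x$. Hence
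\[
s_i\le ix+\frac nx\,s_{i-1}.
\]
Taking $x=\sqrt{ns_{i-1}}$ gives $s_i\le(i+1)\sqrt{ns_{i-1}}$. So $s_1=O(n^{1/2})$, $s_2=O(n^{3/4})$ and $s_3=O(n^{7/8})$.
\end{proof}

\begin{thebibliography}{BKNP04}

\bibitem[AA66]{AA} J.~F. Adams and M.~F. Atiyah, \emph{$K$-theory and the Hopf invariant}, Quart. J. Math. Oxford (2) \textbf{17} (1966), 31--38.

\bibitem[AFS12]{AFS} P.~Albers, U.~Frauenfelder and J.~P. Solomon, \emph{A $\Gamma$-structure on Lagrangian Grassmannians}, arXiv preprint (2012); Comment. Math. Helv. \textbf{89} (2014).

\bibitem[BKNP04]{BKNP} T.~Bauer, N.~Kitchloo, D.~Notbohm and E.~K. Pedersen, \emph{Finite loop spaces are manifolds}, Acta Math. \textbf{192} (2004), 5--31.

\bibitem[BK66]{BK} G.~E. Bredon and A.~Kosinski, \emph{Vector fields on $\pi$-manifolds}, Ann. of Math. (2) \textbf{84} (1966), 85--90.

\bibitem[Bro61]{B1} W.~Browder, \emph{Torsion in $H$-spaces}, Ann. of Math. (2) \textbf{74} (1961), 24--51.

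\bibitem[Bro62]{B2} W.~Browder, \emph{Homotopy type of differentiable manifolds}, Colloquium on Algebraic Topology, Aarhus, 1962.

\bibitem[Bro63]{B3} W.~Browder, \emph{On differential Hopf algebras}, Trans. Amer. Math. Soc. \textbf{107} (1963), 153--176.

\bibitem[Bro69]{B4} W.~Browder, \emph{The Kervaire invariant of framed manifolds and its generalization}, Ann. of Math. (2) \textbf{90} (1969), 157--186.

\bibitem[Bro72]{B5} W.~Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.

\bibitem[BS62]{BS} W.~Browder and E.~Spanier, \emph{$H$-spaces and duality}, Pacific J. Math. \textbf{12} (1962), 411--414.

\bibitem[BT63]{BT} W.~Browder and E.~Thomas, \emph{On the projective plane of an $H$-space}, Illinois J. Math. \textbf{7} (1963), 492--502.

\bibitem[Brn72]{Br} E.~H. Brown, Jr., \emph{Generalizations of the Kervaire invariant}, Ann. of Math. (2) \textbf{95} (1972), 368--383.

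\bibitem[BM82]{BM} S.~R. Bullett and I.~G. Macdonald, \emph{On the Adem relations}, Topology \textbf{21} (1982), 329--332.

\bibitem[CW88]{CW} S.~Cappell and S.~Weinberger, \emph{Which $H$-spaces are manifolds? I}, Topology \textbf{27} (1988), 377--386.

\bibitem[CD71]{CD} C.~R. Curjel and R.~R. Douglas, \emph{On $H$-spaces of finite dimension}, Topology \textbf{10} (1971), 385--389.

\bibitem[HQ18]{HQ} B.~Hanke and P.~Quast, \emph{$\Gamma$-structures and symmetric spaces}, Algebr. Geom. Topol. \textbf{18} (2018); arXiv:1602.06753.

\bibitem[Hop41]{Ho} H.~Hopf, \emph{\"Uber die Topologie der Gruppen-Mannigfaltigkeiten und ihre Verallgemeinerungen}, Ann. of Math. (2) \textbf{42} (1941), 22--52.

\bibitem[Hub69]{Hu} J.~R. Hubbuck, \emph{Generalized cohomology operations and $H$-spaces of low rank}, Trans. Amer. Math. Soc. \textbf{141} (1969), 335--360.

\bibitem[Kam73]{Kam} J.~Kaminker, \emph{The tangent bundle of an $H$-manifold}, Proc. Amer. Math. Soc. \textbf{41} (1973), 305--308.

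\bibitem[Kan88]{Kane} R.~M. Kane, \emph{The homology of Hopf spaces}, North-Holland, 1988.

\bibitem[KN02]{KN} N.~Kitchloo and D.~Notbohm, \emph{Quasi finite loop spaces are manifolds}, arXiv:math/0209103.

\bibitem[MM65]{MM} J.~W. Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) \textbf{81} (1965), 211--264.

\bibitem[Seg74]{Se} G.~Segal, \emph{Categories and cohomology theories}, Topology \textbf{13} (1974), 293--312.

\bibitem[Smi67]{Sm} L.~Smith, \emph{Homological algebra and the Eilenberg--Moore spectral sequence}, Trans. Amer. Math. Soc. \textbf{129} (1967), 58--93.

\bibitem[Tho61]{Th} E.~Thomas, \emph{On functional cup-products and the transgression operator}, Arch. Math. \textbf{12} (1961), 435--444.

\end{thebibliography}
\end{document}
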